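# Stability of viscous shock profiles of symmetric hyperbolic–parabolic systems under nonintegrable perturbations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a viscous shock profile of a dissipative symmetric hyperbolic–parabolic system, of any amplitude, satisfies a nonlinear orbital stability estimate in $H^2$ if and only if it is spectrally stable. The perturbation need not be integrable. If the endstates are strictly hyperbolic, it tends to zero in $H^2$. For small $L^1\cap H^2$ perturbations we obtain the $L^p$ decay rates of the heat kernel and convergence of the shock location, for Lax and undercompressive profiles alike. The proof uses local energy estimates in place of Green's function bounds.

## Section 1. Introduction

We study systems
$$G(\tilde U)_t+F(\tilde U)_x=(B(\tilde U)\tilde U_x)_x,\qquad \tilde U=(\tilde u,\tilde v)\in\mathcal U\subset\mathbb R^{n-r}\times\mathbb R^r,\tag{1.1}$$
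with $\mathcal U$ open, near a smooth nonconstant traveling wave $\bar U(x-st)$ with endstates $U_\pm\in\mathcal U$. Replacing $F$ by $F-sG$, we take $s=0$. The structural assumptions are those of Kawashima [Kaw]:

(A1) $dF$, $dG$, $B$ are symmetric, and $dG>0$.

(A2) At $U_\pm$, the kernel of $B\,dG^{-1}$ contains no eigenvector of $dF\,dG^{-1}$.

(A3) $B=\operatorname{diag}(0,b)$, with $b>0$ of size $r\times r$.

We assume also regularity and noncharacteristicity:

(H0) $F,G,B\in C^\infty$.

(H1) The block $dF_{11}$ is invertible along the profile and at $U_\pm$.

(H2) $dF(U_\pm)$ is invertible.

Put $\bar G=G(\bar U)$ and $\mathsf H=dG(\bar U)^{-1}$. In the conservative variable, the linearized operator is $Lw=-(\Phi w)_x$, where
$$\Phi w=dF(\bar U)\mathsf Hw-B(\bar U)(\mathsf Hw)_x-(dB(\bar U)\mathsf Hw)\bar U'=:\mathsf A(x)w-\mathsf B(x)w_x.\tag{1.2}$$
Translation invariance gives $\Phi\bar G'=0$.

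Let $a_j^\pm$ be the distinct eigenvalues of $\mathsf A_\pm=dF\,dG^{-1}(U_\pm)$, and $P_j^\pm$ their eigenprojections. We call $a_j^\pm$ *outgoing* if $\pm a_j^\pm>0$ and *incoming* otherwise. Let $\mathcal O_\pm$ be the sum of the outgoing eigenspaces, and set $\iota=n-\dim\mathcal O_--\dim\mathcal O_+$. The shock is of Lax, undercompressive or overcompressive type according as $\iota=1$, $\iota<1$ or $\iota>1$.

By *spectral stability* we mean the following two conditions.

(D1) $L$ has no $L^2$ eigenvalue $\lambda\ne0$ with $\operatorname{Re}\lambda\ge0$.

(D2) If $LW+\sigma\bar G'=0$ with $\sigma\in\mathbb R$, $W'\in H^1$ and $W(\pm\infty)\in\mathcal O_\pm$, then $W\in\mathbb R\bar G'$.

These restate the Evans function condition of [ZH, MZ.2], with a simple zero at the origin. For Lax shocks, (D2) amounts to transversality of the profile together with inviscid stability (Lemma 2.2).

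Mascia and Zumbrun [MZ.1, Theorem 1.3] proved orbital stability of weak Lax profiles under small $L^1\cap H^3$ perturbations, with decay rate $(1+t)^{-\frac12(1-1/p)}$ in $L^p$, $p\ge2$. In [MZ.2, MZ.3] they replaced weakness by spectral stability. Yang and Zumbrun [YZ] included undercompressive profiles, for $L^1\cap H^4$ data. These results bound the shock location without showing that it converges. Convergence and pointwise asymptotics are known for algebraically decaying data [HRZ, RZ, LZe], and the question of convergence for $L^1$ data is raised in [YZ].

Nonintegrable perturbations have been treated by the method of $a$-contraction with shifts. It covers, for instance, weak Navier–Stokes shocks [KVW], weak extremal shocks of strictly parabolic systems [KMV], and certain large scalar shocks [VWZ]. The two cited results for systems give convergence in $L^\infty$. To our knowledge, it has been open whether spectral stability suffices when the perturbation is not integrable. We show that it is the exact condition.

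Throughout, $U_0=\tilde U_0-\bar U$ and $U(x,t)=\tilde U(x+\delta(t),t)-\bar U(x)$.

**Theorem 1.1.** *Under (A1)–(A3) and (H0)–(H2), the following are equivalent.*

(i) *Conditions (D1) and (D2) hold.*

(ii) *There is $C$ such that, whenever $|U_0|_{H^2}$ is small enough, (1.1) has a global solution in $\bar U+C([0,\infty);H^2)$ and, for some $\delta\in C^1$,*
$$|\delta(0)|^2+\sup_{t\ge0}|U|_{H^2}^2+\int_0^\infty\big(|U(0,t)|^2+|U_x|_{H^1}^2+\dot\delta^2\big)\,dt\le C|U_0|_{H^2}^2.\tag{1.3}$$

*When they hold, $\delta$ can be chosen so that also*
$$|U|_{L^p}+|U_x|_{H^1}+|\dot\delta|\to0\quad\text{as }t\to\infty,\qquad 2<p\le\infty.\tag{1.4}$$
*Moreover, $|U|_{H^2}\to0$ under the following condition, which is vacuous for strictly hyperbolic endstates:*

(H3) *For each multiple eigenvalue $a_j^\pm$, the cubic form $\xi\cdot(d^2F-a_j^\pm d^2G)(U_\pm)(\xi,\xi)$ vanishes on $\ker(dF-a_j^\pm dG)(U_\pm)$.*

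**Theorem 1.2.** *Assume (A1)–(A3), (H0)–(H2), (D1) and (D2). If $\zeta_0=|U_0|_{L^1\cap H^2}$ is small enough, then*
$$|U|_{L^p}\le C\zeta_0(1+t)^{-\frac12(1-1/p)}\quad(2\le p\le\infty),\qquad |U_x|_{H^1}+|\dot\delta|\le C\zeta_0(1+t)^{-1/2}.\tag{1.5}$$
*Furthermore, $|\delta|\le C\zeta_0$, and $\delta(t)$ has a limit $\delta_\infty$. For a Lax shock, the limit is determined by*
$$\int(G(\tilde U_0)-\bar G)\,dx+\delta_\infty[G]\in\mathcal O_-\oplus\mathcal O_+,\qquad [G]=G(U_+)-G(U_-).\tag{1.6}$$

**Corollary 1.3.** *Let (A1)–(A3) and (H0) hold near a state $U_*$. Let $a_p$ be a simple, genuinely nonlinear eigenvalue of $dF\,dG^{-1}$, and let the eigenvalues of $dF_{11}dG_{11}^{-1}$ have constant multiplicity and differ from $a_p$. Then (1.3)–(1.6) hold, for the respective classes of data, for every Lax $p$-profile lying sufficiently near $U_*$.*

**Remark 1.4.** For smooth coefficients, Corollary 1.3 contains the main theorem of [MZ.1], with one derivative fewer and a stronger gradient bound. Constant multiplicity is kept there only because it is a hypothesis of the spectral theorem we quote. Theorems 1.1 and 1.2 do not need it, as was suspected in [MZ.1, Remark 1.2]. Nor do they need the eigenvalues of $dF_{11}dG_{11}^{-1}$ to have a common sign, as in [MZ.3, HRZ]. At large amplitude, the theorems apply to the strong ideal-gas Navier–Stokes shocks for which Humpherys [Hu] has verified the Evans condition.

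**Remark 1.5.** Our constants depend on the profile, whereas the smallness thresholds of [KVW, KMV] are uniform over weak shocks. We do not treat the partially symmetric systems of [MZ.3, YZ]. Necessity in Theorem 1.1 refers to the estimate (1.3), which by Lemma 2.1 fails for every overcompressive profile. We obtain no rate for $\delta\to\delta_\infty$, and we do not know whether convergence in $L^2$ requires (H3).

For $L^2$ data the quadratic terms are supercritical, so a Duhamel iteration does not close. We argue instead as follows. Energy estimates reduce the problem to a time-integrated bound near the shock. By (D2), the solution there is controlled by the flux of incoming energy, up to a quantity $\mathcal Y$ that behaves like a second time derivative. Unlike the solution itself, $\mathcal Y$ can be estimated perturbatively from the resolvent. The incoming flux is controlled by an energy identity and an interaction functional.

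The weights and compensating matrices below descend from Goodman [Go], Shizuta and Kawashima [SK], and their combination in [MZ.3]. Resolvent estimates were applied to shock stability by Kreiss and Kreiss [KK]. The interaction functional is of Glimm type, as in Bianchini and Bressan [BB]. Such functionals are applied to quadratic densities by Ifrim and Tataru [IT], and one is used by He, Huang, Liu and Xu [HHLX] in the $H^2$ theory of viscous rarefaction waves.

**Plan of the paper.** Section 2 analyzes (D2) and verifies spectral stability of weak shocks. Section 3 establishes the local energy bounds, and Section 4 deduces linearized stability. The two theorems are proved in Section 5.

## Section 2. Spectral stability

**2.1. Preliminaries.** We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ norm and pairing, and $\operatorname{Re}M$ for the symmetric part of a matrix. Superscripts $I$ and $II$ denote the first $n-r$ and the last $r$ components. Fix a smooth nonincreasing $\chi$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

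By (H1), the profile equation reduces near $U_\pm$ to an ODE for $\bar v$ with linearization
$$M_\pm=b^{-1}\big(dF_{22}-dF_{21}dF_{11}^{-1}dF_{12}\big)(U_\pm).$$
The bracket is symmetric and, by (H2), invertible. Hence $M_\pm$ have real nonzero eigenvalues. Fix $\theta>0$ smaller than their moduli. The letter $\mathsf e$ stands for any smooth function that is $O(e^{-\theta|x|})$ together with each of its derivatives. Thus $\bar U'=\mathsf e$. Set
$$\|w\|_*^2=\int e^{-\theta|x|}|w|^2dx,\qquad \mathcal N(w)^2=\|w\|_*^2+|w_x|_{H^1}^2.$$
Then $\mathcal N(w)$ is equivalent to $|w(0)|+|w_x|_{H^1}$, and
$$|w(x)|\le C(1+|x|)^{1/2}\mathcal N(w),\qquad \|Lw\|\le C\mathcal N(w).\tag{2.1}$$

We shall also use the normal variables $\tilde Z=(\tilde z,\tilde v)$, $\tilde z=G^I(\tilde U)$. All changes of dependent variable are made locally, near $\bar U(x)$. Multiplying (1.1) by $(\partial\tilde U/\partial\tilde Z)^T$ gives
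$$m_1\tilde z_t+\alpha_{11}\tilde z_x+\alpha_{12}\tilde v_x=0,\qquad m_2\tilde v_t+\alpha_{21}\tilde z_x+\alpha_{22}\tilde v_x=(b\tilde v_x)_x.\tag{2.2}$$
Here $m_1=dG_{11}^{-1}$ and $m_2$ are symmetric positive definite, $(\alpha_{ij})$ is symmetric, and $A_*:=m_1^{-1}\alpha_{11}=dF_{11}dG_{11}^{-1}$. Condition (A2) says that $\alpha_{21}y\ne0$ for every eigenvector $y$ of $A_*$ at $U_\pm$.

For $Z=(z,v)=\mathsf Tw:=(w^I,(\mathsf Hw)^{II})$, the equation $w_t=Lw+\mathsf T^{-1}g$ becomes
$$z_t+A_*z_x+\gamma v_x=\mathsf eZ+g^I,\qquad v_t-\beta v_{xx}+\kappa z_x+\kappa_1v_x=\mathsf eZ+g^{II},\tag{2.3}$$
with $\gamma=m_1^{-1}\alpha_{12}$, $\beta=m_2^{-1}b$ and $\kappa=m_2^{-1}\alpha_{21}+\mathsf e$, evaluated along the profile.

By the standard theory of symmetric hyperbolic–parabolic systems, $L$ generates a $C^0$ semigroup on each $H^k$, $k\ge0$, with domain $\{w\in H^k:Lw\in H^k\}$. Eliminating $z_x$ from the stationary form of (2.3) shows that on this domain $v\in H^{k+2}$ and $z\in H^{k+1}$. In particular,
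$$|w|_{H^{k+1}}\le C_k(|Lw|_{H^k}+|w|_{H^k}).\tag{2.4}$$

**2.2. The stationary problem.** In the variable $(u,v)=\mathsf Hh$, the first block of $\Phi h=g$ determines $u$ algebraically. The second block is then an ODE $v'=M(x)v+O(g)$, with $M(\pm\infty)=M_\pm$.

Suppose $LW+\sigma\bar G'=0$ and $W'\in H^1$. Then $\Phi W=\sigma\bar G+\mathsf c$ for a constant $\mathsf c$, so such $W$ are smooth and form a finite-dimensional space. For $\pm x>0$,
$$\mathsf A_\pm W=\sigma G(U_\pm)+\mathsf c+\mathsf BW'+O(e^{-\theta|x|/2}).$$
Hence the limits $W_\pm$ in (D2) exist, $W-W_\pm\in L^2(\mathbb R_\pm)$, and
$$\mathsf A_+W_+-\mathsf A_-W_-=\sigma[G].\tag{2.5}$$

Let $\chi_-(x)=\chi(x+1)$ and $\chi_+=1-\chi_-$.

**Lemma 2.1.** *Assume (D2). Then $\iota\le1$, and the following hold.*

(a) *For $g\in H^1$, the equation $LW+\sigma\bar G'=g_x$ has a solution $(W,\sigma)$ with $W=h+\chi_-W_-+\chi_+W_+$, $W_\pm\in\mathcal O_\pm$, $\|h\|\le C\|g\|$ and $|W_\pm|\le C\|g\|_*$.*

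(b) *There is $\pi(x)$ with $\pi'=\mathsf e$, $L^*\pi=0$, $\pi(\pm\infty)\perp\mathcal O_\pm$ and $\langle\pi,\bar G'\rangle=1$. It is constant if $\iota=1$.*

**Proof.** Write $n_+$ for the number of positive eigenvalues. As $M_\pm$ are hyperbolic, $\partial_x-M:H^1\to L^2$ is Fredholm of index $n_+(M_-)-n_+(M_+)$ [P, Sa]. By the inertia formula for Schur complements, $n_+(M_\pm)=n_+(\mathsf A_\pm)-n_+(dF_{11}(U_\pm))$. The last term is the same at both ends, by (H1). So $\Phi$ has index $\iota$ as a map from $\{h\in L^2:(\mathsf Hh)^{II}\in H^1\}$ to $L^2$.

By (2.4) and (D2), $\ker\Phi=\mathbb R\bar G'$. Hence $\iota\le1$, and $(\operatorname{Range}\Phi)^\perp$ has an orthonormal basis $\varpi_1,\dots,\varpi_{1-\iota}$. These functions solve the adjoint ODE, so $\varpi_k=\mathsf e$.

With $W$ as in (a), consider the map
$$\mathcal T(h,W_-,W_+,\sigma,\mathsf c)=-\Phi W+\sigma\bar G+\mathsf c\ \in\ L^2\oplus\chi_-\mathbb R^n\oplus\chi_+\mathbb R^n.$$
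Its index is $\iota+(n-\iota)+1+n-2n=1$. Its kernel is one-dimensional, by (2.4) and (D2). Thus $\mathcal T$ is onto.

For (a), write $g=g^0+\sum\langle\varpi_k,g\rangle\varpi_k$. Solve $-\Phi h=g^0$, choose a preimage under $\mathcal T$ of each $\varpi_k$, and note that $|\langle\varpi_k,g\rangle|\le C\|g\|_*$.

For (b), the functions $\pi$ with $\pi'\in\operatorname{span}\{\varpi_k\}$ satisfy $L^*\pi=\Phi^*\pi'=0$ and form a space of dimension $n+1-\iota$. Some nonzero $\pi$ therefore satisfies the $n-\iota$ conditions $\pi(\pm\infty)\perp\mathcal O_\pm$. Since $\mathcal T$ is onto, every test function has the form $LW+\sigma\bar G'$ with $W_\pm\in\mathcal O_\pm$. Integration by parts gives $\langle\pi,LW\rangle=0$. Hence $\langle\pi,\bar G'\rangle\ne0$, and we normalize. ∎

**Lemma 2.2.** *For a Lax shock, (D2) holds if and only if the $L^2$ kernel of $\Phi$ is $\mathbb R\bar G'$ and $\mathbb R^n=\mathcal O_-\oplus\mathcal O_+\oplus\mathbb R[G]$.*

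**Proof.** Under these conditions, (2.5) forces $W_\pm=0$ and $\sigma=0$, so $W\in\ker\Phi$. Conversely, (D2) makes $\Phi$ onto. Any $(W_-,W_+,\sigma)\in\mathcal O_-\times\mathcal O_+\times\mathbb R$ satisfying (2.5) then extends to an element of $\ker\mathcal T$, and so vanishes. ∎

**Proof of Corollary 1.3, given the theorems.** Hypotheses (H1) and (H2) are clear in the frame of the shock. Condition (D1), under the stated assumptions, is the theorem of Humpherys and Zumbrun [HuZ]; see [MZ.1, Theorem 2.2].

As the amplitude tends to zero, $\mathcal O_-$, $\mathbb R[G]$ and $\mathcal O_+$ tend to the spectral subspaces at $U_*$ for the speeds below, equal to and above $a_p$. Their sum is therefore direct. Also, $M(x)$ is uniformly close to a constant matrix with real spectrum and a simple zero eigenvalue. Apply variation of constants in the norm $\sup e^{-\mu|x|}|v|$, with $\mu$ half the spectral gap. It shows that a bounded solution of $v'=Mv$ vanishes if its center component vanishes at $x=0$. Thus $\dim\ker\Phi=1$, and Lemma 2.2 applies. ∎

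## Section 3. Local energy bounds

Fix $\phi\in C_c^\infty$ with $\langle\phi,\bar G'\rangle=1$. Define
$$\Pi w=w-\langle\phi,w\rangle\bar G',\qquad X^k=\{w\in H^k:\langle\phi,w\rangle=0\},\qquad \mathcal L=\Pi L.$$
Thus $\mathcal Lw=Lw+\sigma(w)\bar G'$, where $\sigma(w)=-\langle L^*\phi,w\rangle=O(\|w\|_*)$, and $\|\mathcal Lw\|\le C\mathcal N(w)$. The operator $\mathcal L$ maps $H^k$ to $H^{k-2}$ for every integer $k$, and generates a semigroup $S(t)$ on $X^k$ for $k\ge0$. Put
$$\mathcal M^2=\mathcal N^2+\|v_{xxx}\|^2,\qquad \mathcal Y(w)=|\mathcal L^2w|_{H^{-8}}.$$

For a quadratic form $E$, let $\dot E(w)=2E(w,\mathcal Lw)$ denote its derivative along the linear flow. We compute for $w$ in $\mathcal D=\{w\in X^2:\mathcal Lw\in X^2\}$. Inequalities (3.3) and (3.6) below extend by density to $X^2$.

**3.1. Damping.**

**Lemma 3.1.** *Let $d=\gamma\beta^{-1}\kappa+\mathsf e$. There are a symmetric, uniformly positive $\Sigma(x)$ and a skew-symmetric $K(x)$, both with derivative $\mathsf e$, such that $\Sigma A_*$ is symmetric and*
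$$\operatorname{Re}(\Sigma d+KA_*)-\tfrac12(\Sigma A_*)'\ge c>0.$$

**Proof.** Let $Q^\pm$ be the projections onto the positive and negative spectral subspaces of $A_*$. They are $m_1$-orthogonal, and smooth by (H1). With $\omega=\exp(-\Lambda\int_0^x\operatorname{sech}\theta x'\,dx')$, put
$$\Sigma=\omega\,(Q^+)^Tm_1Q^++\omega^{-1}(Q^-)^Tm_1Q^-,\qquad Y=\operatorname{Re}(\Sigma d)-\tfrac12(\Sigma A_*)'.\tag{3.1}$$

Suppose $A_*(x)y=\mu y$ with $\pm\mu>0$. Since $Q^\mp y=0$, the quadratic form $(Q^\mp)^T\alpha_{11}Q^\mp$ and its $x$-derivative both vanish on $y$. Therefore
$$y\cdot Yy=\omega^{\pm1}\Big(y\cdot m_1d\,y+\tfrac12\Lambda|\mu|\operatorname{sech}(\theta x)\,y\cdot m_1y+O(e^{-\theta|x|})|y|^2\Big),$$
with the $O$-term independent of $\Lambda$. At $x=\pm\infty$ we have $y\cdot m_1d\,y=\alpha_{21}y\cdot b^{-1}\alpha_{21}y>0$. Limits of unit eigenvectors are eigenvectors, so the expression is positive outside a bounded interval independent of $\Lambda$. For large $\Lambda$ it is positive on that interval too.

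Now fix $x\in[-\infty,\infty]$, and let $\mu_i$, $Q_i$ be the distinct eigenvalues and the eigenprojections of $A_*(x)$. The skew-symmetric matrix $K=2\sum_{i\ne j}Q_i^TYQ_j/(\mu_i-\mu_j)$ satisfies
$$Y+\operatorname{Re}(KA_*)=\sum_iQ_i^TYQ_i>0$$
at $x$. With the same $K$, positivity persists near $x$. The inequality is convex in $K$, so a finite partition of unity on $[-\infty,\infty]$ completes the proof. ∎

Set $\mathcal R_1=\|Z\|_*+\|v_x\|$ and $\mathcal R_2=\|Z\|_*+\|Z_x\|+\|v_{xx}\|$.

**Lemma 3.2.** *For $k=1,2$ there is a quadratic form $E_k$, with*
$$c\|\partial_x^kZ\|^2-C\|\partial_x^{k-1}Z\|^2\le E_k(Z)\le C|\partial_x^{k-1}Z|_{H^1}^2,$$
*such that solutions of (2.3) satisfy*
$$\frac{d}{dt}E_k+c\big(\|\partial_x^kz\|^2+\|\partial_x^{k+1}v\|^2\big)\le C\big(\mathcal R_k^2+|g|_{H^{k-1}}^2\big)+\langle\Sigma\partial_x^kz,\partial_x^kg^I\rangle.\tag{3.2}$$
*Here $\Sigma$ has the form (3.1) and depends on $k$.*

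**Proof.** Let $y=\partial_x^kz$, $q=\partial_x^{k+1}v$ and $\mathcal R=\mathcal R_k+|g|_{H^{k-1}}$. Up to errors $O(\mathcal R)$ in $L^2$,
$$\partial_x^{k-1}z_t=-A_*y,\qquad \partial_x^{k-1}v_t=\beta q-\kappa y,\qquad y_t=-A_*y_x-\gamma q+\mathsf e_ky+\partial_x^kg^I.$$
Apply Lemma 3.1 with $d=\gamma\beta^{-1}\kappa-\mathsf e_k$. Write $\simeq$ for equality up to $O(\mathcal R(\mathcal R+\|y\|+\|q\|))$. Then
$$\begin{aligned}
\tfrac{d}{dt}\tfrac12\langle\Sigma y,y\rangle&\simeq\langle(\tfrac12(\Sigma A_*)'+\Sigma\mathsf e_k)y,y\rangle-\langle\Sigma y,\gamma q\rangle+\langle\Sigma y,\partial_x^kg^I\rangle,\\
\tfrac{d}{dt}\langle\Sigma y,\gamma\beta^{-1}\partial_x^{k-1}v\rangle&\simeq\langle\Sigma y,\gamma q\rangle-\langle\Sigma y,\gamma\beta^{-1}\kappa y\rangle,\\
\tfrac{d}{dt}\tfrac12\langle K\partial_x^{k-1}z,y\rangle&\simeq-\langle KA_*y,y\rangle,\\
\tfrac{d}{dt}\tfrac12\langle m_2\partial_x^kv,\partial_x^kv\rangle&\simeq-\langle bq,q\rangle+\langle m_2q,\kappa y\rangle.
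\end{aligned}$$
In the last three lines, the term containing $\partial_x^kZ_t$ has been integrated by parts once. The first three right-hand sides add up to at most $-c\|y\|^2+\langle\Sigma y,\partial_x^kg^I\rangle$. Take for $E_k$ the sum of the first three forms and a small multiple of the fourth. ∎

From (1.2), integration by parts and Young's inequality, $E_0=\langle w,\mathsf Hw\rangle$ satisfies
$$\dot E_0+c\|(\mathsf Hw)^{II}_x\|^2\le C\|w\|_*^2.\tag{3.3}$$
For the linear flow, (3.2) holds with $g=\sigma(w)\mathsf T\bar G'$. Define $\mathcal E_1=\Lambda_0E_0+\Lambda_1E_1+E_2$, with $\Lambda_0\gg\Lambda_1\gg1$. The derivatives in each $\mathcal R_k$ are absorbed by the dissipation of the preceding form. Hence
$$\mathcal E_1\sim|w|_{H^2}^2,\qquad \dot{\mathcal E}_1+c\mathcal M^2\le C\|w\|_*^2.\tag{3.4}$$

**3.2. Incoming energy.** It remains to control $\|w\|_*$. Let $P^\pm$ be the sum of the incoming projections $P_j^\pm$. For $R\ge1$, put
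$$\rho_\pm(x)=1-\chi(\pm x/R),\qquad \mathcal I_R(w)=\sum_\pm\int|\rho_\pm'|\,|P^\pm w|^2dx.$$
In the next two lemmas, constants depend on $R$ only where indicated.

**Lemma 3.3.** *Assume (D2). For all large $R$, all $\epsilon>0$ and all $w\in X^2$,*
$$\|w\|_*^2\le C\,\mathcal I_R(w)+\epsilon\mathcal N(w)^2+C_{R,\epsilon}\mathcal Y(w)^2.$$

**Proof.** By Section 2.2, the space $\mathcal K=\{W:\mathcal N(W)<\infty,\ \langle\phi,W\rangle=0,\ \mathcal LW=0\}$ is finite-dimensional. On it, $\mathcal I_R(W)\to\sum|P^\pm W_\pm|^2$ as $R\to\infty$, and this limit is positive definite by (D2). So $\|W\|_*^2\le C\mathcal I_R(W)$ on $\mathcal K$ for all large $R$.

Suppose the assertion fails with this $C$, for some such $R$ and some $\epsilon$. Then there are $w_m\in X^2$ with
$$\mathcal N(w_m)=1,\qquad \mathcal Y(w_m)\to0,\qquad \|w_m\|_*^2\ge C\mathcal I_R(w_m)+\epsilon.$$
By (2.1), a subsequence converges to some $W$ locally uniformly, in $\|\cdot\|_*$, and weakly for the norm $\mathcal N$. Thus $\|W\|_*^2\ge C\mathcal I_R(W)+\epsilon$.

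The function $V=\mathcal LW$ lies in $X^0$ and satisfies $\mathcal LV=0$. By (2.4) it belongs to $\mathcal K$. Its limits vanish, so $V=0$ by (D2). Hence $W\in\mathcal K$, a contradiction. ∎

Define
$$\mathcal E_R=\sum_\pm\int\rho_\pm\big(\tfrac12P^\pm w\cdot\mathsf H_\pm P^\pm w+w\cdot K_\pm w_x\big)dx,\qquad K_\pm=\sum_{\substack{i\text{ incoming}\\ j\text{ outgoing}}}\frac{(P_i^\pm)^T\mathsf H_\pm\mathsf B_\pm P_j^\pm}{a_j^\pm-a_i^\pm}.$$
The second term is chosen to cancel the viscous coupling between incoming and outgoing modes.

**Lemma 3.4.** *For $R\ge1$,*
$$\mathcal E_R\ge-CR^{-1/8}|w|_{H^2}^2-C_R\mathcal Y^2,\tag{3.5}$$
$$\dot{\mathcal E}_R+c\,\mathcal I_R\le CR^{-1/8}\mathcal N^2+C_R\mathcal Y^2.\tag{3.6}$$

**Proof.** We treat the left half-line and drop the index $-$, so that $\mathsf A,\mathsf B,\mathsf H$ are constant. The right half-line is symmetric.

We first show that
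$$|\rho w_{xx}|_{H^{-1}}\le CR^{-1/8}\mathcal N+C_R\mathcal Y.\tag{3.7}$$
On $x<0$,
$$\mathcal L^2w=(\mathsf A-\mathsf B\partial_x)^2w_{xx}+\sum_{i\le4}\mathsf e\,\partial_x^iw+\sigma(\mathcal Lw)\bar G'.$$
Multiply by $\rho$ and commute it with $(\mathsf A-\mathsf B\partial_x)^2$. The commutator and the exponentially decaying terms are $O(\mathcal N/R)$ in $H^{-8}$. The matrix $\mathsf A-i\xi\mathsf B=(dF-i\xi B)\mathsf H$ has a uniformly bounded inverse for real $\xi$, because $dF_{11}$ is invertible and its Schur complement is $b(M_--i\xi)$. Hence $|\rho w_{xx}|_{H^{-8}}\le C(\mathcal Y+\mathcal N/R)$. Interpolation with $\|\rho w_{xx}\|\le\mathcal N$ gives (3.7).

Since $K=P^TK$, the integrand of $\mathcal E_R$ is at least $-C\rho|w_x|^2$. Now
$$\int\rho|w_x|^2=-\langle w,\rho w_{xx}\rangle-\int\rho'w\cdot w_x,$$
so (3.5) follows from (3.7).

For (3.6), write $w_t:=\mathcal Lw=-\mathsf Aw_x+\mathsf Bw_{xx}+\mathsf r$. The remainder $\mathsf r$ has exponentially decaying coefficients, and by (2.1) it contributes $O(\mathcal N^2/R)$ below. The matrices $\mathsf{HA}$, $\mathsf{HB}$ and $\mathsf HP$ are symmetric. Up to that contribution,
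$$\frac{d}{dt}\int\tfrac12\rho\,Pw\cdot\mathsf HPw=\tfrac12\int\rho'Pw\cdot\mathsf{HA}Pw-\int\rho\,Pw_x\cdot\mathsf{HB}w_x-\int\rho'Pw\cdot\mathsf{HB}w_x,$$
$$\frac{d}{dt}\int\rho\,w\cdot Kw_x=\int\rho\,w_x\cdot(K\mathsf A-\mathsf A^TK)w_x-\int\rho'Pw\cdot Kw_t+O\big(\mathcal N|\rho w_{xx}|_{H^{-1}}\big).$$
Since $\rho'\le0$, the first term of the first line is at most $-c\int|\rho'||Pw|^2$. The other two terms containing $\rho'$ are $O(R^{-1/2}\mathcal I_R^{1/2}\mathcal N)$. Finally, $K\mathsf A-\mathsf A^TK=P^T\mathsf{HB}(I-P)$, so the two remaining integrals add up to $-\int\rho\,Pw_x\cdot\mathsf{HB}Pw_x\le0$. Young's inequality and (3.7) give (3.6). ∎

**Proposition 3.5.** *Assume (D2). For suitable $\Lambda$ and $R$, the form $\mathcal E=\mathcal E_1+\Lambda\mathcal E_R$ satisfies*
$$c|w|_{H^2}^2-C\mathcal Y^2\le\mathcal E\le C|w|_{H^2}^2,\qquad \dot{\mathcal E}+c\mathcal M^2\le C\mathcal Y^2.\tag{3.8}$$

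**Proof.** Insert Lemma 3.3, with $\epsilon$ small, into (3.4). The coefficient of $\mathcal I_R$ does not depend on $R$, so a fixed multiple $\Lambda$ of (3.6) absorbs it. Then take $R$ large. ∎

## Section 4. Linearized stability

We assume (D1) and (D2) until Proposition 4.5.

**Lemma 4.1.** *For $\operatorname{Re}\lambda\ge0$, $\lambda\ne0$, the resolvent $(\lambda-\mathcal L)^{-1}$ exists on $X^2$ and has norm at most $C(1+|\lambda|^{-2})$.*

**Proof.** The region is connected and meets the resolvent set, so an a priori bound suffices. Let $W\in\mathcal D$ be complex-valued, and let $f=(\lambda-\mathcal L)W$. Then
$$|\lambda|\,\|W\|\le C\mathcal N(W)+\|f\|.\tag{4.1}$$
Extend our quadratic forms as Hermitian forms, so that $\dot E(W)=2\operatorname{Re}\lambda\,E(W)-2\operatorname{Re}E(W,f)$.

For $|\lambda|\le1$, (3.8) gives $\mathcal N^2\le C\mathcal Y^2+C|W|_{H^2}|f|_{H^2}$. Since $\mathcal L^2W=\lambda\mathcal LW-\mathcal Lf$, we have $\mathcal Y\le C(|\lambda|\mathcal N+\|f\|)$. For $|\lambda|\le\lambda_1$, with $\lambda_1$ small, we absorb the term $|\lambda|\mathcal N$. Then (4.1) yields
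$$|\lambda|^2|W|_{H^2}^2\le C|f|_{H^2}^2+C|W|_{H^2}|f|_{H^2},$$
which gives the required bound.

For $|\lambda|\ge\lambda_1$, (3.4) and (4.1) give
$$|W|_{H^2}+|\lambda|\,\|W\|\le C(\|W\|_*+|f|_{H^2}).$$
If there were no uniform bound, there would be $\lambda_m,W_m$ with $|W_m|_{H^2}=1$ and $f_m\to0$. Then $\lambda_m$ is bounded and $\|W_m\|_*\ge c$. A weak limit satisfies $\mathcal LW=\lambda W$, with $0\ne W\in X^2$. But then $W-\lambda^{-1}\sigma(W)\bar G'$ is an eigenfunction of $L$, contrary to (D1). ∎

Fix a large $\lambda_0$ and put $J=\lambda_0(\lambda_0-\mathcal L)^{-1}$. By (2.4), $J^2$ maps $X^0$ to $X^2$. Also, $\mathcal LJ=\lambda_0(J-1)$ is bounded on both spaces.

**Lemma 4.2.** *If $w_t=\mathcal Lw+f$ in $X^0$ on $[0,T]$, then, with $C$ independent of $T$,*
$$\sup_{[0,T]}\mathcal Y(w)^2+\int_0^T\mathcal Y(w)^2dt\le C\Big(\|w(0)\|^2+\int_0^T\|f\|^2dt\Big).$$

**Proof.** Extend $f$ by zero. After subtracting $\chi(t)S(t)w(0)$, we may assume that $w(0)=0$. Put $w^\circ=\mathcal L^2J^4w$. Then $\mathcal L^2w=(1-\mathcal L/\lambda_0)^4w^\circ$, so $\mathcal Y(w)\le C\|w^\circ\|$.

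The Laplace transform of $w^\circ$ is obtained from that of $J^2f$ by applying
$$(\lambda-\mathcal L)^{-1}(\mathcal LJ)^2=\big(\lambda^2(\lambda-\mathcal L)^{-1}-\lambda-\mathcal L\big)J^2.$$
By Lemma 4.1, this operator on $X^2$ is analytic and uniformly bounded in $\operatorname{Re}\lambda>0$: use the left side for $|\lambda|\ge1$ and the right side otherwise. The Paley–Wiener theorem now bounds $\int_0^\infty|w^\circ|_{H^2}^2dt$. For the supremum, apply Duhamel's formula for $w^\circ$ on $[s,t]$ and average over $s\in[t-1,t]$, taking $w^\circ=0$ at negative times. ∎

**Proposition 4.3.** *For $w_0\in X^2$,*
$$\sup_{t\ge0}|S(t)w_0|_{H^2}^2+\int_0^\infty\mathcal N(S(t)w_0)^2dt\le C|w_0|_{H^2}^2.\tag{4.2}$$

**Proof.** Integrate (3.8), apply Lemma 4.2, and use the density of $\mathcal D$. ∎

To state the decay bounds, put
$$\mathcal N_\infty(w)=|w|_{L^\infty}+\mathcal N(w),\qquad \|w\|_{(t)}=\|w\|+(1+t)^{1/4}\mathcal N_\infty(w).$$

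**Corollary 4.4.** *For $g\in H^1$ and $f\in L^1\cap L^2$,*
$$\|S(t)J^6\Pi g_x\|_{(t)}\le C(1+t)^{-1/2}\|g\|+C(1+t)^{-1/4}\|g\|_*,\tag{4.3}$$
$$\|S(t)J^6\Pi f\|_{(t)}\le C(1+t)^{-1/4}|f|_{L^1}.\tag{4.4}$$

**Proof.** By (4.2),
$$t\,|S(t)J^2\mathcal Lw_0|_{H^2}^2\le C\int_0^t|J^2\mathcal LS(s)w_0|_{H^2}^2ds\le C\int_0^t\mathcal N(S(s)w_0)^2ds\le C|w_0|_{H^2}^2.$$
(Compare [BCT] for the general theory of such bounds.) By the semigroup property,
$$|S(t)\mathcal L^kJ^6h|_{H^2}\le C(1+t)^{-k/2}\|h\|,\qquad h\in X^0,\quad k=0,1,2.$$

Next, we claim that $\mathcal N_\infty(w)^2\le C|w|_{H^2}|\mathcal Lw|_{H^2}$ on $\mathcal D$. For $\mathcal N$, this follows from (3.8) and $\mathcal Y^2\le C\|w\|\|\mathcal Lw\|$. For the supremum on $\mathbb R_\pm$, let $\Psi=\Phi w-\sigma(w)(\bar G-G(U_\pm))$. Then $\Psi_x=-\mathcal Lw$, so $|\Psi|^2\le C|w|_{H^1}\|\mathcal Lw\|$ there. Since $\mathsf A_\pm w=\Psi+O(\mathcal N)$, the claim follows. Consequently,
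$$\|S(t)\mathcal L^kJ^6h\|_{(t)}\le C(1+t)^{-k/2}\|h\|,\qquad k=0,1.\tag{4.5}$$

Let $\ell=(1+t)^{1/2}$. Take $W$ from Lemma 2.1(a), and set $W^\ell=h+\chi(|x|/\ell)(\chi_-W_-+\chi_+W_+)$. Then
$$\Pi g_x=\mathcal L\Pi W^\ell+\Pi L(W-W^\ell),$$
$$\|W^\ell\|\le C(\|g\|+\ell^{1/2}\|g\|_*),\qquad \|L(W-W^\ell)\|\le C\ell^{-1/2}\|g\|_*.$$
So (4.5) gives (4.3).

Finally, write $f=f^\ell+g_x$, where $f^\ell=\ell^{-1}1_{[0,\ell]}*f$ and $g=((1-x/\ell)1_{[0,\ell]})*f$. Each of $\ell^{1/2}\|f^\ell\|$, $\ell^{-1/2}\|g\|$ and $|g|_{L^\infty}$ is at most $|f|_{L^1}$. Thus (4.3) and (4.5) give (4.4). ∎

**Proposition 4.5.** *Conversely, the bound on the integral in (4.2) implies (D1) and (D2).*

**Proof.** If $V$ is an eigenfunction violating (D1), then $0\ne\Pi V\in X^2$ and $S(t)\Pi V=e^{\lambda t}\Pi V$. The integral diverges.

If $W$ violates (D2), then $\Pi W\ne0$ and $\mathcal L\Pi W=0$. For large $\ell$, put
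$$V(x,t)=\Pi W(x)-\sum_{\pm,\,j}1_{\pm x>0}\,(1-\chi)\Big(\frac{|x|-|a_j^\pm|t}{\ell}\Big)P_j^\pm W_\pm.$$
Only outgoing modes occur in the sum, and each front travels at its characteristic speed. Hence $V(t)\in X^2$, $|V(0)|_{H^2}\le C\ell^{1/2}$ and $|V_t-\mathcal LV|_{H^2}\le C\ell^{-3/2}$. By Duhamel's formula and Minkowski's inequality, $\int_0^{\ell^2}\mathcal N(V)^2dt\le C\ell$. But $V=\Pi W$ on $|x|\le\ell$, so this integral is at least $c\ell^2$. This is impossible for large $\ell$. ∎

## Section 5. Nonlinear stability

We use the standard local theory [Kaw, Se], to which the background profile adds only smooth lower-order terms. For small $U_0\in H^2$ there is a unique solution with
$$\tilde U-\bar U\in C([0,T];H^2)\cap C^1([0,T];L^2),\qquad \tilde v-\bar v\in L^2(0,T;H^3).$$
It continues as long as it stays $H^2$-close to a translate of $\bar U$. The energy computations below are justified at this regularity by Friedrichs mollification.

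Assume (D1) and (D2). By the implicit function theorem, choose $\delta\in C^1$ so that
$$w(x,t)=G(\tilde U(x+\delta(t),t))-\bar G(x)$$
satisfies $\langle\phi,w\rangle=0$. Then $|\delta(0)|+|w(0)|_{H^2}\le C|U_0|_{H^2}$, and likewise in $L^1\cap H^2$. The $L^p$, $H^2$ and $\mathcal N$ norms of $w$ are equivalent to those of $U$. The perturbation equation is
$$w_t=Lw+\dot\delta\bar G'+N_x,\qquad N=\dot\delta w+O(|w|^2+|w||w_x|).\tag{5.1}$$
Equivalently,
$$w_t=\mathcal Lw+\Pi N_x,\qquad \dot\delta=\sigma(w)-\langle\phi,N_x\rangle.\tag{5.2}$$

We work on an interval $[0,T]$ on which $|w|_{H^2}\le\zeta$, with $\zeta$ small. Taylor expansion and (5.2) give
$$|\dot\delta|\le C\mathcal N,\qquad \|N_x\|+|\dot\delta-\sigma(w)|\le C\zeta\mathcal N.\tag{5.3}$$

**5.1. Energy estimates.** On $\mathbb R_\pm$, let $w_j=P_j^\pm w$ and $e_j=\frac12w_j\cdot\mathsf H_\pm w_j$. Define
$$\Gamma^2=\sum_\pm\sum_{i\ne j}\int_{\mathbb R_\pm}|w_i|^2|w_j|^2dx.$$
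We give the arguments on $\mathbb R_-$ and drop the index. Let $\mathsf F''$ be the second derivative of $F\circ G^{-1}$ at $G(U_-)$.

Call a smooth function $\eta$ on $\operatorname{Range}P_j$ *admissible* if $\eta(0)=0$, $\eta'(0)=0$, $\eta''$ is bounded, and the one-form $\eta'(y)P_j\mathsf F''(y,dy)$ is closed. For $y_i=dG(U_-)\xi_i\in\operatorname{Range}P_j$, the chain rule gives
$$y_1\cdot\mathsf H\mathsf F''(y_2,y_3)=\xi_1\cdot(d^2F-a_jd^2G)(\xi_2,\xi_3).$$
By (A1), this is symmetric in all three arguments. Hence $e_j$ is admissible. Under (H3), closedness holds for every $\eta$, since either the eigenspace is a line or $P_j\mathsf F''$ vanishes on it.

**Lemma 5.1.** *For admissible $\eta$, we have on $\mathbb R_-$*
$$\eta'(w_j)P_jN_x=\big(\dot\delta\,\eta(w_j)+\mathsf q\big)_x+\mathsf r,\tag{5.4}$$
$$\eta(w_j)_t+\big((a_j-\dot\delta)\eta(w_j)+\mathsf q_j\big)_x=\mathsf r_j,\tag{5.5}$$
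*where*
$$|\mathsf q|\le C|w_j||w|(|w|+|w_x|),\qquad |\mathsf r|_{L^1}\le C\mathcal N(\zeta\mathcal N+\Gamma),$$
$$|\mathsf q_j|\le C|w_j|(|w|^2+|w_x|),\qquad |\mathsf r_j|_{L^1}\le C\mathcal N(\mathcal N+\Gamma).$$
*The constants depend on $\eta$ only through $\sup|\eta''|$.*

**Proof.** Write
$$N=\dot\delta w-\tfrac12\mathsf F''(w,w)+N^1,\qquad N^1=O\big(|w|^3+|w||w_x|+e^{-\theta|x|}|w|^2\big).\tag{5.6}$$
Then $\eta'P_jN^1_x=(\eta'P_jN^1)_x+O(|w_x||N^1|)$. The last term is $O(\zeta\mathcal N^2)$ in $L^1$, because
$$\||w|^3\|\le C\|w\|^2\|w_x\|.\tag{5.7}$$

With $\hat w=w-w_j$, split
$$\mathsf F''(w,w_x)=\mathsf F''(w_j,\partial_xw_j)+\mathsf F''(w_j,\hat w_x)+\mathsf F''(\hat w,w_x),$$
and apply $\eta'(w_j)P_j$. By closedness, the first term is the $x$-derivative of a function $O(|w_j|^3)$. The second is $(\eta'P_j\mathsf F''(w_j,\hat w))_x+O(|w_j||\hat w||w_x|)$. The third is $O(|w_j||\hat w||w_x|)$. These errors are $O(\Gamma\mathcal N)$ in $L^1$, which proves (5.4).

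For (5.5), apply $\eta'(w_j)P_j$ to (5.1). We have $\eta'P_j\mathsf Bw_{xx}=(\eta'P_j\mathsf Bw_x)_x+O(|w_x|^2)$, and all terms with exponentially decaying coefficients are $O(\mathcal N^2)$ in $L^1$. ∎

**Lemma 5.2.** *There is a functional $\mathcal G$ with $0\le\mathcal G\le C\|w\|^4$ and $\frac{d}{dt}\mathcal G+c\Gamma^2\le C\zeta^2\mathcal N^2$.*

**Proof.** For $a_i>a_j$, (5.5) gives
$$\frac{d}{dt}\iint_{x<x'<0}e_i(x)e_j(x')=-(a_i-a_j)\int_{\mathbb R_-}e_ie_j+\int_{\mathbb R_-}(e_i\mathsf q_j-e_j\mathsf q_i)+O\big(\zeta^2\mathcal N(\mathcal N+\Gamma)\big).$$
Here the interior terms in $\dot\delta$ cancel, and the flux through $x'=0$ is $O(\mathcal N^2)$. The middle integrand is $O(|w_i||w_j|(|w|^3+|w||w_x|))$, so its integral is $O(\zeta\Gamma\mathcal N)$ by (5.7). Sum over all such pairs, add the analogous integrals over $0<x<x'$, and use Young's inequality. ∎

**Proposition 5.3.** *For small $\zeta$ there are functionals $\tilde{\mathcal E}$ and $\mathcal F$, with $c|w|_{H^2}^2-C\mathcal Y^2\le\tilde{\mathcal E}\le C|w|_{H^2}^2$ and $\mathcal F\sim\mathcal N^2$, such that*
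$$\frac{d}{dt}\tilde{\mathcal E}+c\mathcal N^2\le C(\mathcal Y^2+\Gamma^2),\tag{5.8}$$
$$\frac{d}{dt}\mathcal F+c\mathcal F\le C\big(\|w_x\|^2+\|w\|_*^2\big).\tag{5.9}$$

**Proof.** We estimate the nonlinear errors in each part of
$$\mathcal E=\mathcal E_0+\Lambda_1E_1+E_2,\qquad \mathcal E_0:=\Lambda_0E_0+\Lambda\mathcal E_R.$$

*Low-order estimate.* We have $\mathcal E_0(w)=\int(w\cdot\mathsf Sw+w\cdot\mathsf Kw_x)$, where $\mathsf K'$ has compact support and, on $\mathbb R_\pm$,
$$\mathsf S=\sum_jc_j^\pm(P_j^\pm)^T\mathsf H_\pm P_j^\pm+O(e^{-\theta|x|}).$$
By (5.2), $\frac{d}{dt}\mathcal E_0-\dot{\mathcal E}_0=2\mathcal E_0(w,\Pi N_x)$. Up to $O(\mathcal N\|N_x\|)$, this is a linear combination of the integrals $\int_{\mathbb R_\pm}w_j\cdot\mathsf H_\pm P_j^\pm N_x$. Apply (5.4), whose boundary terms at $x=0$ are $O(\zeta\mathcal N^2)$. With (5.3), we obtain
$$\frac{d}{dt}\mathcal E_0=\dot{\mathcal E}_0+O(\zeta\mathcal N^2+\mathcal N\Gamma).$$

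*Derivative estimates.* We evaluate $E_1$, $E_2$, and the term $v_{xxx}$ in $\mathcal M$, on the exact normal perturbation $Z=\tilde Z(\cdot+\delta)-\bar Z$. It satisfies $\mathcal N(Z-\mathsf Tw)\le C\zeta\mathcal N$ and $|Z-\mathsf Tw|_{H^2}\le C\zeta|w|_{H^2}$.

By (2.2), $Z$ solves (2.3) with $g=\sigma(w)\mathsf T\bar G'+\hat g$. Denote by a tilde the coefficients evaluated on the solution. Then $\hat g$ consists of:

- the terms $(\dot\delta-\sigma(w))\bar Z'$ and $\dot\delta Z_x$;
- coefficient differences of size $O(Z)$ multiplying $Z_x$ and, in the second block only, $v_{xx}$;
- in the second block only, terms $O(|Z_x||v_x|)$;
- quadratic Taylor remainders in $Z$ multiplied by derivatives of the profile.

Put $y=z_{xx}$. Since $H^1\subset L^\infty$,
$$|\hat g|_{H^1}\le C\zeta\mathcal M,\qquad \hat g^I_{xx}=-(\tilde A_*-A_*-\dot\delta)y_x+O_{L^2}(\zeta\mathcal M),$$
$$|Z_t|_{H^1}\le C\mathcal M,\qquad y_t=-(\tilde A_*-\dot\delta)y_x+O_{L^2}(\mathcal M).$$
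Thus every contribution of $\hat g$ to (3.2) is $O(\zeta\mathcal M^2)$, except for the one containing $y_x$.

To treat that term, let $\tilde\Sigma$ be (3.1) with $m_1,Q^\pm$ evaluated on the solution, and put $\tilde E_2=E_2+\frac12\langle(\tilde\Sigma-\Sigma)y,y\rangle$. The terms containing $y_x$ now add up to
$$-\big\langle y,[\tilde\Sigma(\tilde A_*-\dot\delta)-\Sigma A_*]\,y_x\big\rangle.$$
The bracket is symmetric and $O(\zeta)$ in $W^{1,\infty}$, so this is $O(\zeta\|y\|^2)$. The other new terms are $O(\zeta\mathcal M^2)$, because $|\tilde\Sigma_t|_{L^\infty}\le C\mathcal M$ and $\|y\|\le C\zeta$.

*Final estimate.* Set $\tilde{\mathcal E}=\mathcal E_0(w)+\Lambda_1E_1(Z)+\tilde E_2(Z)$. The combination of inequalities that proved (3.8) now gives
$$\frac{d}{dt}\tilde{\mathcal E}+c\mathcal M^2\le C(\mathcal Y^2+\zeta\mathcal M^2+\mathcal N\Gamma).$$
This implies (5.8).

For (5.9), take $\mathcal F=\tilde E_2+\Lambda_2(\|Z_x\|^2+\|Z\|_*^2)$, with $\Lambda_2$ large. The added term has time derivative $O(\mathcal M(\|Z_x\|+\|Z\|_*))$. Combine this with the estimate for $\tilde E_2$, the inequality $\|v_{xx}\|^2\le\|v_x\|\|v_{xxx}\|$, and Young's inequality. ∎

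**5.2. Proof of Theorem 1.1.**

*Sufficiency.* Add a large multiple of Lemma 5.2 to (5.8), integrate, and apply Lemma 4.2 to (5.2). By (5.3),
$$|w(T)|_{H^2}^2+\int_0^T(\mathcal N^2+\Gamma^2)\,dt\le C|w(0)|_{H^2}^2+C\zeta^2\int_0^T\mathcal N^2dt.$$
For small $\zeta$, the last term is absorbed. By continuation, the solution with sufficiently small data is global. The estimate can be restarted at any time $s\ge0$, which gives
$$\sup_{t\ge s}|w(t)|_{H^2}^2+\int_s^\infty(\mathcal N^2+\Gamma^2)\,dt\le C|w(s)|_{H^2}^2.\tag{5.10}$$
This proves (1.3).

*Convergence.* The right side of (5.9) is integrable in time, so $\mathcal N\to0$. Since $|w|_{L^\infty}^2\le2\|w\|\|w_x\|$, we obtain (1.4).

Under (H3), the functions $\eta_\nu=e_j\,\chi(e_j/\nu)$ are admissible, with $\eta_\nu''$ bounded uniformly in $\nu>0$. Integrating (5.5) gives
$$\int_{\mathbb R_-}\eta_\nu(w_j(t))\le\int_{\mathbb R_-}\eta_\nu(w_j(s))+C\int_s^\infty(\mathcal N^2+\Gamma^2).$$
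For large $t$ the left side equals $\int_{\mathbb R_-}e_j(t)$, because $|w|_{L^\infty}\to0$. The first term on the right tends to zero with $\nu$, by dominated convergence. Let $t\to\infty$, then $\nu\to0$, then $s\to\infty$. With the same argument on $\mathbb R_+$, we conclude that $\|w\|\to0$.

*Necessity.* Assume (ii), and let $w_0\in X^2$. Take data with $G(\tilde U_0)=\bar G+\epsilon w_0$, and define $w$ using the shift provided by (ii). Equation (5.1) still holds, so $(\Pi w)_t=\mathcal L\Pi w+\Pi N_x$. By (1.3), $N_x=O(\epsilon^2)$ in $L^2_{x,t}$. Also, $w(0)=\delta(0)\bar G'+\epsilon w_0+O(\epsilon^2)$ in $L^2$.

Hence $\epsilon^{-1}\Pi w(t)\to S(t)w_0$ in $L^2$ for each $t$. Since $\mathcal N(\Pi w)\le C\mathcal N(w)$, lower semicontinuity and Fatou's lemma turn (1.3) into the integral bound in (4.2). Proposition 4.5 then gives (i). ∎

**5.3. Nonlinear iteration.** We now prove (1.5). Define
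$$\Theta(t)=\sup_{s\le t}\big((1+s)^{1/4}\|w(s)\|+(1+s)^{1/2}\mathcal N_\infty(w(s))\big).$$
By (5.1) and (2.1), for $s\le t$,
$$\|N(s)\|\le C\Theta^2(1+s)^{-3/4},\qquad \|N(s)\|_*\le C\mathcal N^2\le C\Theta^2(1+s)^{-1}.$$
In addition, $\int_0^\infty\|N\|_*\,ds\le C\zeta_0^2$, by (5.10).

Let $w^\flat=J^6w$. Duhamel's formula and Corollary 4.4 bound $\|w^\flat(t)\|$ (with $\mu=\frac14$) and $\mathcal N_\infty(w^\flat(t))$ (with $\mu=\frac12$) by
$$C\zeta_0(1+t)^{-\mu}+C\int_0^t\big((1+t-s)^{-\mu-1/4}\|N\|+(1+t-s)^{-\mu}\|N\|_*\big)ds\le C(\zeta_0+\Theta^2)(1+t)^{-\mu}.$$
For the term in $\|N\|_*$, we used the integral bound on $[0,t/2]$ and the pointwise bound on $[t/2,t]$.

To pass from $w^\flat$ to $w$, note that $w-w^\flat=((1-\mathcal L/\lambda_0)^6-1)w^\flat$. Hence $|w-w^\flat|_{H^{-10}}\le C\|\mathcal Lw^\flat\|\le C\mathcal N(w^\flat)$. By interpolation, for every $\epsilon>0$,
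$$|w-w^\flat|_{H^1}\le\epsilon\mathcal N(w)+C_\epsilon\mathcal N(w^\flat).\tag{5.11}$$
For small $\epsilon$, (5.9) becomes $\frac{d}{dt}\mathcal F+c\mathcal F\le C\mathcal N(w^\flat)^2$. Therefore $\mathcal N(w)\le C(\zeta_0+\Theta^2)(1+t)^{-1/2}$. Using (5.11) again, we find $\Theta\le C(\zeta_0+\Theta^2)$. By continuity, $\Theta\le C\zeta_0$, which is (1.5).

**5.4. The shock location.** We first show that the solution is negligible, on the diffusive scale, along an incoming characteristic that reaches the shock at a late time $t$. For an incoming speed $a=a_j^\pm$, put
$$w^t(\xi,\tau)=t^{1/2}w(x,s),\qquad N^t(\xi,\tau)=tN(x,s),\qquad s=t\tau,\quad x=t^{1/2}\xi-a(t-s).$$

**Lemma 5.4.** *As $t\to\infty$, both $w^t$ and $N^t$ tend to zero in $L^1(I\times(0,1))$, for every bounded interval $I$.*

**Proof.** Take $a=a_j^->0$. By (1.5),
$$|w^t|\le C\zeta_0\tau^{-1/2},\qquad \|w^t(\tau)\|\le C\zeta_0\tau^{-1/4},\qquad \|N^t(\tau)\|\le C\tau^{-3/4}.\tag{5.12}$$
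So it suffices to prove convergence on compact subsets of $\mathbb R\times(0,1)$. On such a set we have $x\le-ct$ and $\tau\ge\tau_0>0$. By (5.10) and (1.5), $w^t_\xi$ is bounded in $L^2$ there, and $t^{1/2}\dot\delta(t\tau)\to0$ in $L^2$.

Let $k\ne j$, and let $\Psi(\xi)$ be nondecreasing with $\Psi'\in C_c^\infty$. Multiply the balance law (5.5) for $e_k$ by $\Psi$, and integrate over $x<0$, $\tau_0t<s<t$. This gives
$$|a_k-a|\,t^{-1/2}\iint\Psi'e_k\,dx\,ds\le C|w(\tau_0t)|_{H^2}^2+Ct^{-1/2}\int_{\tau_0t}^t\|w\|\,\mathcal N_\infty(w)\,ds\to0.$$
Thus $P_kw^t\to0$ in $L^2_{loc}$.

The remaining component satisfies
$$\partial_\tau P_jw^t=P_j\mathsf B_-w^t_{\xi\xi}+P_jN^t_\xi,$$
up to errors that are exponentially small on compact subsets of $\mathbb R\times[0,1)$. By the Aubin–Lions lemma, every sequence $t\to\infty$ has a subsequence along which $w^t\to V=P_jV$ in $L^2_{loc}$. By (5.6), $N^t\to-\frac12\mathsf F''(V,V)$.

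Since $w(0)\in L^1$, the initial values $w^t(\cdot,0)$ tend to zero in $L^1_{loc}$. Using (5.12) near $\tau=0$, we see that $V$ is a weak solution, with zero data, of
$$V_\tau=P_j\mathsf B_-V_{\xi\xi}-\tfrac12\big(P_j\mathsf F''(V,V)\big)_\xi.$$
By (A2), $P_j\mathsf B_-$ is positive definite on $\operatorname{Range}P_j$ for the inner product given by $\mathsf H_-$. Duhamel's formula and (5.12) therefore give
$$\|V(\tau)\|\le C\zeta_0\int_0^\tau(\tau-\tau')^{-1/2}\,\tau'^{-1/2}\,\|V(\tau')\|\,d\tau'.$$
So the finite quantity $\sup\tau^{1/4}\|V(\tau)\|$ is at most $C\zeta_0$ times itself. For small $\zeta_0$, this forces $V=0$. ∎

**End of the proof of Theorem 1.2.** Take $\pi$ from Lemma 2.1(b). The vectors $\pi_j^\pm=(P_j^\pm)^T\pi(\pm\infty)$ vanish for outgoing $j$. For $\ell\ge1$ and $0\le s\le t$, define
$$\psi(x,s)=\pi(x)-\sum_{\pm,\,j}1_{\pm x>0}\,(1-\chi)\Big(\frac{|x|-|a_j^\pm|(t-s)}{\ell}\Big)\pi_j^\pm.$$
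This is a rough substitute for the kernel $e$ of [MZ.1]. It is bounded and equals $\pi$ on $|x|\le\ell$. It also satisfies $\|\psi(t)\|\le C\ell^{1/2}$ and $\langle\psi,\bar G'\rangle=1+O(e^{-\theta\ell})$.

The functions $\psi_x-\pi'$ and $\psi_s+L^*\psi$ are supported in the union $\Omega$ of the incoming strips
$$\ell\le\pm x-|a_j^\pm|(t-s)\le2\ell.$$
They are $O(\ell^{-1})$ and $O(\ell^{-2})$ respectively, the latter because the first-order terms with limiting coefficients cancel. Testing (5.1) against $\psi$ gives
$$\delta(t)-\delta(0)=\langle\psi(t),w(t)\rangle-\langle\psi(0),w(0)\rangle+\int_0^t\langle\pi',N\rangle\,ds+\mathrm{Err},$$
$$|\mathrm{Err}|\le C\iint_\Omega\big(\ell^{-2}|w|+\ell^{-1}|N|\big)\,dx\,ds+Ce^{-\theta\ell}\int_0^t|\dot\delta|\,ds.$$
Here $\int_0^\infty|\langle\pi',N\rangle|\,ds\le C\zeta_0^2$, by (5.10). With $\ell=(1+t)^{1/2}$, the Cauchy–Schwarz inequality and the bounds of Section 5.3 show that every term is $O(\zeta_0)$. Thus $|\delta|\le C\zeta_0$.

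Now take $\ell=\epsilon t^{1/2}$, with $\epsilon>0$ fixed, and let $t\to\infty$. Lemma 5.4 gives $\mathrm{Err}\to0$. Dominated convergence gives $\langle\psi(0),w(0)\rangle\to\langle\pi,w(0)\rangle$. Finally, $|\langle\psi(t),w(t)\rangle|\le C\epsilon^{1/2}$. Since $\epsilon$ is arbitrary,
$$\delta(t)\to\delta_\infty=\delta(0)-\langle\pi,w(0)\rangle+\int_0^\infty\langle\pi',N\rangle\,ds.$$

In the Lax case $\pi$ is constant, annihilates $\mathcal O_-\oplus\mathcal O_+$, and satisfies $\pi\cdot[G]=1$. Since $\int w(0)\,dx=\int(G(\tilde U_0)-\bar G)\,dx+\delta(0)[G]$, we obtain (1.6). ∎
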